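\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\rb}{\bar\rho}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sel}{\mathrm{Sel}}
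\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Counting imaginary quadratic fields with\\
prescribed cyclic $\ell$-class group and specified splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\ell$ be an odd prime, $k\ge0$, and $\kappa=1/(1+(k+1)\ell^k)$. We show that
$\gg X^{\kappa}/\log X$ imaginary quadratic fields of absolute discriminant at most $X$ have
$\ell$-class group isomorphic to $\ZZ/\ell^k\ZZ$ and arbitrarily prescribed splitting at finitely
many primes. We also show that, for every prime $\ell$ and every $n\ge1$, infinitely many imaginary
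quadratic fields with given split and inert primes have a class group containing a cyclic subgroup
of order $n$ and of index prime to $\ell$. The proofs evaluate a trace formula at $n$-th powers of
Frobenius elements.

\medskip\noindent
\textbf{Class groups of imaginary quadratic fields $\cdot$ trace formula $\cdot$ Galois deformations}

\noindent
\textbf{MSC Primary: 11R29 $\cdot$ MSC Secondary: 11F33, 11F72, 11F80, 11R11}
\end{abstract}

\noindent
For an odd prime $\ell$, Cohen and Lenstra \cite{CL} predict that each finite abelian $\ell$-group
is the $\ell$-class group of a positive proportion of imaginary quadratic fields. Classical methods
bound this group from one side at a time. Nagell \cite{Na} and Yamamoto \cite{Ya} constructed fields
with an ideal class of any given order, and Soundararajan \cite{So} counted such fields, but these
constructions do not limit the size of the $\ell$-class group. In the other direction, Hartung
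\cite{Ha} found infinitely many fields whose class number is prime to $\ell$. For $\ell\ge5$,
Kohnen and Ono \cite{KO} found $\gg\sqrt X/\log X$ of them up to discriminant $X$; see Ho\`ang
\cite{Ho} for a recent extension to CM fields. Much more is known about $2$-class groups
\cite{DMW,Sm} and about indivisibility by $3$ \cite{BV}.

Applications usually ask for local conditions as well. After work of Horie \cite{Hor} and Bruinier
\cite{Br}, Wiles \cite{Wi15} obtained a field of class number prime to $\ell$ with prescribed split,
inert, and ramified odd primes, provided that these avoid certain residue classes. Beckwith
\cite{Be} made his theorem quantitative. Beckwith, Raum, and Richter \cite{BRR} proved existence
for an arbitrary finite set of odd split primes, when no inert or ramified primes are prescribed.

In this paper we replace the trivial group in their theorem by any cyclic $\ell$-group, allow all
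splitting conditions, and replace existence by a power lower bound. We write $-D_L$, $\Cl_L$, and
$h_L$ for the discriminant, class group, and class number of an imaginary quadratic field $L$.
Given a disjoint union $S=S_+\cup S_-\cup S_0$ of finite sets of primes, we say that $L$ has
\emph{type $S$} if it is split at $S_+$, inert at $S_-$, and ramified at $S_0$. The primes $2$ and
$\ell$ may belong to $S$.

\begin{maintheorem}\label{thm:A}
Let $\ell\ge3$ be prime, $k\ge0$, and $S=S_+\cup S_-\cup S_0$ arbitrary. For all large $X$, the
number of imaginary quadratic fields $L$ with $D_L\le X$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item the $\ell$-part of $\Cl_L$ is isomorphic to $\ZZ/\ell^k\ZZ$,
\item $L$ has type $S$,
\end{enumerate}
is
\[
  \gg_{\ell,k,S}\ \frac{X^{\kappa}}{\log X},
  \qquad\text{where}\quad \kappa=\frac1{1+(k+1)\ell^k}.
\]
\end{maintheorem}

For $k=0$ this is a bound of Kohnen--Ono strength. For $k=1$ it gives
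$\gg X^{1/(2\ell+1)}/\log X$ fields whose class number is exactly divisible by $\ell$.

Our second result is qualitative. It includes $\ell=2$, and it combines control of the $\ell$-part
with divisibility by other primes.

\begin{maintheorem}\label{thm:B}
Let $\ell\ge2$ be prime and $n\ge1$. Let $S=S_+\cup S_-\cup S_0$, with $S_0=\emptyset$ if $\ell=2$.
Then there are infinitely many imaginary quadratic fields $L$ of type $S$ such that $\Cl_L$ has a
cyclic subgroup of order $n$ whose index is prime to $\ell$.
\end{maintheorem}

\begin{remark}\leavevmode
\begin{enumerate}[label=(\arabic*),nosep]
\item Theorem A of \cite{BRR} is the case $n=1$, $S_-=S_0=\emptyset$. If $\ell\nmid n$, then
Theorem~\ref{thm:B} keeps the conclusion $\ell\nmid h_L$ and adds $n\mid h_L$.
\item Our results fall short of the Cohen--Lenstra prediction in two ways. We do not obtain a
positive proportion, and we do not reach non-cyclic groups. Each term of the trace formula below
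supplies only one relation in a class group.
\end{enumerate}
\end{remark}

Theorem~\ref{thm:B} follows from its case $n=1$ by the next statement.

\begin{maintheorem}\label{thm:C}
Let $\ell\ge2$ be prime, $n\ge1$, and $S$ a finite set of primes. Let $L_0$ be an imaginary
quadratic field with $\ell\nmid h_{L_0}$ that is ramified at some prime outside $S\cup\{2,3,\ell\}$.
Then there is an imaginary quadratic field $L$ with $L\otimes\QQ_v\cong L_0\otimes\QQ_v$ for all
$v\in S$, such that $\Cl_L$ has a cyclic subgroup of order $n$ whose index is prime to $\ell$.
\end{maintheorem}

As in \cite{Hor,Wi15}, we write sums of class numbers as traces of Galois representations. Our sums
run over elements that generate the $n$-th power of an ideal. A local condition of the kind used by
Yamamoto \cite{Ya} forces the class of this ideal to have order exactly $n$. It then remains to show
that the sum is not divisible by $\ell n$. To count fields we vary a ramified prime $P$, as in
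\cite{KO}. The difficulty is that Sturm's bound does not apply to coefficients indexed by $n$-th
powers. We use Ramakrishna's method \cite{Ra,KR} to produce one component of the Hecke algebra that
is, to first order, independent of $P$. When $n$ is a power of $\ell$, the $n$-th power map is
additive modulo $\ell$, and this lets us cut out that component with indices polynomial in $P$.

Section~\ref{sec:trace} sets up the trace formula. Section~\ref{sec:rigid} constructs the
deformations, and Section~\ref{sec:sturm} contains the variant of Sturm's bound that we need.
Theorem~\ref{thm:A} is proved in Section~\ref{sec:A}, and Theorems~\ref{thm:B} and~\ref{thm:C} in
Section~\ref{sec:BC}.

\section{A trace formula for class numbers}\label{sec:trace}

Fix an isomorphism $\overline\QQ_\ell\cong\mathbb C$. Let $\Gamma$ be the absolute Galois group of
$\QQ$, and let $\Gamma_v\supset I_v$ be decomposition and inertia groups at $v$. Let $\chi$ be the
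$\ell$-adic cyclotomic character and $\omega$ its reduction.

Let $B$ be a definite quaternion algebra over $\QQ$, let $G$ be the algebraic group
$B^\times/\QQ^\times$, and put $G_v=G(\QQ_v)$. Let $U_v\subset G_v$ be the image of the units of a
maximal order, and normalize $\vol(U_v)=1$. If $B$ is ramified at $v$, then $[G_v:U_v]=2$, and
there is a reduction map $\red\colon U_v\to\FF_{v^2}^\times/\FF_v^\times$.

The space of locally constant functions on $G(\QQ)\backslash G(\mathbb A_f)$ is a
multiplicity-free sum of irreducible representations $\pi$. The one-dimensional ones are
$\eta\circ\Nrd$ with $\eta^2=1$. By \cite{JL}, the others correspond to the newforms of weight $2$
and trivial character that are discrete series wherever $B$ ramifies. We use the same letter for
$\pi$ and its newform. At a ramified prime, the character $\eta\circ\Nrd$ of $G_v$ corresponds to
the twisted Steinberg representation $\mathrm{St}\otimes\eta$. We need these cases of local-global
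compatibility.

\begin{theorem}[\cite{Ca,Sa}, see also {\cite[\S3.1]{DDT}}]\label{thm:lg}
Let $\rho_\pi\colon\Gamma\to\GL_2(\overline\ZZ_\ell)$, with $\det\rho_\pi=\chi$, be attached to a
newform $\pi$ of weight $2$ and trivial character.
\begin{enumerate}[label=(\arabic*),nosep]
\item Let $\pi_v$ be unramified. If $v\ne\ell$, then $\rho_\pi$ is unramified at $v$ and
$\tr\rho_\pi(\Frob_v)=a_v(\pi)$. If $v=\ell$, then $\rb_\pi$ is finite flat at $\ell$.
\item Let $\eta^2=1$. Then $\pi_v=\mathrm{St}\otimes\eta$ if and only if $\rho_\pi|_{\Gamma_v}$ has a
stable line with character $\eta\chi$.
\item Let $\pi$ occur on $G$, let $B$ ramify at $v\neq\ell$, and let $\theta$ be a character of
$\FF_{v^2}^\times/\FF_v^\times$ with $\theta^2\ne1$, also viewed as a tame character of $I_v$. Then
$\pi_v|_{U_v}$ contains $\theta$ if and only if $\rho_\pi|_{I_v}\cong\theta\oplus\theta^{-1}$. In
this case $\pi_v|_{U_v}=\theta\oplus\theta^{-1}$.
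\end{enumerate}
\end{theorem}

Let $N$ be a finite set of primes containing those at which $B$ ramifies. Let $f=\bigotimes f_v$,
where $f_v$ is locally constant and compactly supported for $v\in N$, and $f_v=\mathbf1_{U_v}$
otherwise. On the Hecke algebra $\cH=\ZZ_\ell[T_p:p\notin N]$ consider the linear form
\begin{equation}\label{eq:lambda}
  \lambda_f(t)=\sum_\pi\tr\pi(f)\,t(\pi),
\end{equation}
where $t(\pi)$ is the eigenvalue of $t$ on $\pi$. Define polynomials $C_j$ by
$C_j(x+y,xy)=x^j+y^j$. For $m$ prime to $N$, put
\[
  t_m=\prod_{p^j\|m,\ j\ge1}C_j(T_p,p).
\]
Thus $t_{p^j}(\pi)=\tr\rho_\pi(\Frob_p^j)$ for $j\ge1$ and $p\ne\ell$. The operator $T_m$ is an
integral combination of the $t_d$ with $d\mid m$. Moreover,
\begin{equation}\label{eq:mult}
  t_{m^n}\,t_{m'^n}\in\sum_{d\mid mm'}\ZZ\,t_{d^n}.
\end{equation}

An element $\gamma\in G(\QQ)$ of infinite order generates an imaginary quadratic field $L_\gamma$,
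and $\gamma/\bar\gamma\in L_\gamma$ is well defined. Its centralizer is the torus
$Z=L_\gamma^\times/\QQ^\times$. We give volume one to the image $Z_v^0\subset Z_v$ of the local
units, and set $O_v(\gamma,f_v)=\int_{Z_v\backslash G_v}f_v(x^{-1}\gamma x)\,dx$. We call
$\gamma\in G(\QQ)$ \emph{relevant} if it is conjugate into the support of $f_v$ for every $v\in N$.

\begin{proposition}\label{prop:trace}
Assume that every relevant $\gamma$ has infinite order and that $L_\gamma$ is neither
$\QQ(\sqrt{-1})$ nor $\QQ(\sqrt{-3})$. Then
\begin{equation}\label{eq:trace}
  \lambda_f(t_m)=\sum_\gamma h_{L_\gamma}\prod_{v\in N}O_v(\gamma,f_v)
  \prod_{p\notin N}O_p\big(\gamma,t_{p^{\ord_p m}}\big),
\end{equation}
where $\gamma$ runs over the relevant conjugacy classes. Furthermore:
\begin{enumerate}[label=(\arabic*),nosep]
\item If $f_v$ is invariant under conjugation by an open subgroup $U\subset U_v$ and
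$\vol(U)f_v$ has values in a ring $A$, then $O_v(\gamma,f_v)\in A$. In particular
$O_p(\gamma,t_{p^j})\in\ZZ$.
\item If $O_p(\gamma,t_{p^j})\ne0$, then $\gamma$ has an integral representative in
$L_\gamma\otimes\QQ_p$ whose norm has valuation $j$.
\item If $\gamma/\bar\gamma$ has valuation $e>0$ at a prime above $p$, then $O_p(\gamma,t_{p^j})$
equals $1$ for $j=e$ and $0$ otherwise.
\item If $\gamma$ is represented by a unit generating the maximal order of $L_\gamma\otimes\QQ_p$,
then $O_p(\gamma,t_1)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Formula \eqref{eq:trace} is the trace formula for the compact quotient
$G(\QQ)\backslash G(\mathbb A_f)$. The volume of $Z(\QQ)\backslash Z(\mathbb A_f)$ is
$h_{L_\gamma}$, because the only units of $L_\gamma$ are $\pm1$. Statement (1) follows from
\[
  O_v(\gamma,f_v)=\sum_{x\in Z_v\backslash G_v/U}
  [Z_v^0:Z_v\cap xUx^{-1}]\,\vol(U)\,f_v(x^{-1}\gamma x).
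\]
So does (4), since the lattices stable under the maximal order form one $Z_p$-orbit.

The operator $T_{p^j}$ is the indicator function of the classes of integral matrices whose
determinant has valuation $j$. We have $t_{p^j}=T_{p^j}-pT_{p^{j-2}}$, where the last term is absent
for $j\le1$. This gives (2). In (3), $\gamma$ translates an axis of the Bruhat--Tits tree by $e$ and
moves the vertices at distance $i$ from it by $e+2i$. Each vertex of the axis is the foot point of
$p^i$ vertices at distance at most $i$. Hence $O_p(\gamma,T_{p^j})$ is $p^{(j-e)/2}$ if
$j-e\in2\ZZ_{\ge0}$ and is $0$ otherwise, which gives (3).
\end{proof}

\section{Rigid deformations \`a la Ramakrishna}\label{sec:rigid}

In this section $\ell$ is odd, $w$ is a prime with $\ell\,\|\,w+1$, and $\Sigma_0$ is a finite set of
primes containing $\ell$ and $w$. We adapt the arguments of \cite{Ra,Ta,KR}.

\begin{lemma}\label{la:rhobar}
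There are a finite set $\Sigma\supset\Sigma_0$ and a surjective, modular representation
$\rb\colon\Gamma\to\GL_2(\FF_\ell)$ with determinant $\omega$, ramified exactly at $\Sigma$ and not
finite flat at $\ell$, such that for each $v\in\Sigma$
\begin{equation}\label{eq:shape}
  \rb|_{\Gamma_v}\cong\eta_v\otimes\mat{\omega}{*}{0}{1}
  \quad\text{is non-split, with $\eta_v$ unramified and $\eta_v^2=1$.}
\end{equation}
\end{lemma}

\begin{proof}
The curve $E_a\colon y^2+xy=x^3+a$ has $c_4=1$ and discriminant $-a(1+432a)$. Its $j$-invariant has
degree two in $a$, and $\SL_2(\FF_\ell)$ has no subgroup of index two. Hence the Galois group of
$E_a[\ell]$ over $\QQ(a)$ is $\GL_2(\FF_\ell)$. Put $a_0=\prod_{v\in\Sigma_0}v$. By Hilbert's
irreducibility theorem, the same is true over $\QQ$ for some integer $a\equiv a_0\pmod{a_0^2}$. This
curve is semistable, hence modular \cite{Wi95,TW}. Let $\Sigma$ be the set of primes at which the
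valuation of its discriminant is prime to $\ell$. The theory of the Tate curve gives the remaining
assertions for $\rb=E_a[\ell]$.
\end{proof}

Call a prime $q\notin\Sigma$ \emph{admissible} if $\rb(\Frob_q)$ is unipotent and nontrivial. Then
$q\equiv1\pmod\ell$, and \eqref{eq:shape} holds at $q$ with $\eta_q=1$. All lifts of $\rb$ will have
determinant $\chi$.

At a prime $v$ where \eqref{eq:shape} holds, call a lift $\rho$ \emph{special} if it has a free
direct summand of rank one on which $\Gamma_v$ acts by $\eta_v\chi$. This summand is unique: it is
the kernel of $\rho(\sigma)-\eta_v\chi(\sigma)$ for any $\sigma\in\Gamma_v$ with $\rb(\sigma)$
non-scalar. So being special is a deformation condition. It is liftable, because
$H^1(\Gamma_v,A(1))=\QQ_v^\times\otimes A$ is right exact in the finite $\ZZ_\ell$-module $A$.

Let $\ad$ be the trace zero adjoint of $\rb$, and let $\fn\cong\FF_\ell(1)$ be the line of nilpotent
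matrices determined by \eqref{eq:shape}. The tangent space $\cL_v$ of the special condition is the
image of $H^1(\Gamma_v,\fn)$ in $H^1(\Gamma_v,\ad)$. Write $h^i$ for $\dim H^i(\Gamma_v,\cdot)$.
Non-splitness gives $h^0(\ad/\fn)=1$. The long exact sequence and the local Euler characteristic
formula then give
\begin{equation}\label{eq:dimL}
  \dim\cL_v-h^0(\ad)=h^1(\fn)-h^0(\fn)-1=
  \begin{cases}0,&v\ne\ell,\\1,&v=\ell.\end{cases}
\end{equation}

For a finite set $Q$ of admissible primes, let $\Sel_Q\subset H^1(\Gamma,\ad)$ consist of the classes
that lie in $\cL_v$ for $v\in\Sigma\cup Q$ and are unramified elsewhere. Let
$\Sel_Q^*\subset H^1(\Gamma,\ad(1))$ be the dual Selmer group. By the Greenberg--Wiles formula
\cite[\S2.3]{DDT}, the difference of their dimensions is the sum of the numbers \eqref{eq:dimL} and a
term $-1$ from the real place. Hence
\begin{equation}\label{eq:balanced}
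  \dim\Sel_Q=\dim\Sel_Q^*.
\end{equation}

\begin{lemma}\label{la:step}
Let $c\in H^1(\Gamma,\ad)$ be either zero or not in $\Sel_Q$. There is a set of admissible primes $q$
of positive natural density such that $c|_{\Gamma_q}=0$ and such that, if $\Sel_Q\ne0$, we have
$\dim\Sel_{Q\cup\{q\}}=\dim\Sel_Q-1$.
\end{lemma}

\begin{proof}
The modules $\ad$ and $\ad(1)$ are absolutely irreducible. They are not isomorphic, as the trace of
$\diag(-1,1)$ shows. Moreover $H^1(\GL_2(\FF_\ell),\ad(i))=0$ for $i=0,1$. Indeed, let
$u=\mat1101$. If $\ell=3$, then $\ad$ is free over $\FF_3[\langle u\rangle]$. If $\ell\ge5$, then
$H^1(\langle u\rangle,\ad(i))$ is a line on which $\diag(a,d)$ acts by the nontrivial character
$(a/d)^{-2}(ad)^i$.

If $\Sel_Q\ne0$, use \eqref{eq:balanced} to choose nonzero $\xi\in\Sel_Q$ and $\psi\in\Sel_Q^*$.
Otherwise omit $\xi$ and $\psi$ in what follows, and likewise omit $c$ if it is zero. By the first
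paragraph and the linear independence of $c$ and $\xi$, the homomorphism
$(c,\xi,\psi)\colon\ker\rb\to\ad\oplus\ad\oplus\ad(1)$ is onto. So there is $\sigma\in\Gamma$ with
$\rb(\sigma)=u$, $c(\sigma)=0$, and $\xi(\sigma),\psi(\sigma)\notin(u-1)\ad$. Chebotarev's theorem
gives a positive density of admissible $q$ at which $c$ is trivial while $\xi$ and $\psi$ are not.

For such $q$, the group $H^1(\Gamma_q,\ad)$ is the direct sum of the unramified line and the line
$\cL_q$. The annihilator of $\psi|_{\Gamma_q}$ under local duality is the unramified line. By global
reciprocity, every class in $\Sel_{Q\cup\{q\}}$ pairs to zero with $\psi$ at $q$, so it is trivial at
$q$. Thus $\Sel_{Q\cup\{q\}}$ is the kernel of restriction from $\Sel_Q$ to the unramified line, and
this restriction does not kill $\xi$.
\end{proof}

Let $R_Q$ be the universal ring for deformations of $\rb$ that are unramified outside
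$\Sigma\cup Q$ and special at every prime of $\Sigma\cup Q$ other than $w$. No condition is imposed at
$w$. Let $\tau\in I_w$ lift a generator of the maximal pro-$\ell$ quotient of $I_w$. For any lift
$\rho$, the matrix $\rho(\tau)$ is conjugate to its $w$-th power. Hence $s\mapsto\tr\rho(\tau)$
makes $R_Q$ an algebra over
\[
  \Lambda=\ZZ_\ell[[s-2]]\big/\big(C_w(s,1)-s\big).
\]
For $s=\delta+\delta^{-1}$ we have $C_w(s,1)-s=\delta^{-w}(\delta^{w+1}-1)(\delta^{w-1}-1)$, which is
a unit multiple of $(\delta^\ell-1)(\delta-1)$ in $\ZZ_\ell[[\delta-1]]$. Therefore $\Lambda$ is free
of rank $(\ell+1)/2$ over $\ZZ_\ell$, and
\begin{equation}\label{eq:Lambda}
  \Lambda\cong\ZZ_\ell[\delta+\delta^{-1}]\subset\ZZ_\ell[\Delta],
  \qquad \Delta=\langle\delta\rangle\text{ cyclic of order }\ell.
\end{equation}
There is a homomorphism from $\Lambda$ to the dual numbers $\FF_\ell[\epsilon]$ with
$s\mapsto2+\epsilon$.

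\begin{proposition}\label{prop:rigid}
There are a finite set $Q$ of admissible primes, a set $\cP$ of admissible primes of positive natural
density, and a nontrivial deformation $\rho_\epsilon$ of $\rb$ to $\FF_\ell[\epsilon]$ with the
following property. For every $P\in\cP$ we have $R_{Q\cup\{P\}}=\Lambda$, and the universal
deformation specializes to $\rho_\epsilon$ under $s\mapsto2+\epsilon$.
\end{proposition}

\begin{proof}
We first show that $\Sel_Q=0$ implies $R_Q=\Lambda$.

Suppose that a lift satisfies $\tr\rho(\tau)=2$. Then $\rho(\tau)-1$ has square zero, and conjugation
by Frobenius multiplies it by $w$. Its image is therefore a line with character $\eta_w\chi$. So the
lifts with $s=2$ are exactly those that are special at $w$. The relative tangent space of $R_Q$ over
$\Lambda$ is thus $\Sel_Q=0$, and $\Lambda\to R_Q$ is onto.

The local problem at $w$ is liftable along surjections of Artinian $\Lambda$-algebras. Indeed, lift
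$\rho(\tau)$ to a matrix $M$ of trace $s$ and determinant $1$. The matrices $M$ and $M^w$ are
residually non-scalar and have the same characteristic polynomial. Their intertwiners thus form a
free module of rank two, compatibly with base change. So the image of Frobenius lifts too, and a
scalar corrects its determinant.

By \eqref{eq:balanced} we have $\Sel_Q^*=0$. Consider the cohomology of $\ad$ with ramification
restricted to $\Sigma\cup Q$. By Poitou--Tate duality, its $H^2$ injects into the sum of the local
$H^2$, and its $H^1$ surjects onto $\bigoplus_vH^1(\Gamma_v,\ad)/\cL_v$. The first fact lets us lift
a deformation along a small surjection of $\Lambda$-algebras. The second lets us adjust the lift to
meet the local conditions. This yields a $\Lambda$-algebra map $R_Q\to\Lambda$, so $R_Q=\Lambda$.

By Lemma~\ref{la:step} there is $Q_0$ with $\Sel_{Q_0}=0$. Let $\rho_\epsilon$ be the specialization
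of the universal deformation over $R_{Q_0}=\Lambda$, and let $c$ be its cohomology class. Then
$c|_{\Gamma_w}\notin\cL_w$, so $c$ lies in no $\Sel_Q$.

If $\Sel_{Q_0\cup\{q\}}=0$ for all admissible $q\notin Q_0$ with $c|_{\Gamma_q}=0$, put $Q=Q_0$.
Otherwise put $Q=Q_0\cup\{q\}$ for some such $q$ with $\Sel_Q\ne0$. In that case $\Sel_Q$ injects
into $\cL_q$ and has dimension one. In both cases Lemma~\ref{la:step} gives a set $\cP$ of positive
density, disjoint from $Q$, with $c|_{\Gamma_P}=0$ and $\Sel_{Q\cup\{P\}}=0$ for $P\in\cP$. Hence
$R_{Q\cup\{P\}}=\Lambda$. Finally, $\rho_\epsilon$ is special at the added primes, since $c$ is
trivial there. It therefore defines a point of $R_{Q\cup\{P\}}=\Lambda$, and at this point
$s=2+\epsilon$.
\end{proof}

\section{A Sturm bound for indices prime to the level}\label{sec:sturm}

Sturm's theorem \cite{St} says that an $\ell$-integral modular form of weight $j$ on $\Gamma_0(M)$
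vanishes modulo $\ell$ if its coefficients do so up to index
$\frac{j}{12}[\SL_2(\ZZ):\Gamma_0(M)]$. We want to discard the indices divisible by a prime
$P\,\|\,M$ and keep a bound that is linear in $P$. In this section $\ell$ is odd, $q$ is the Fourier
variable, and $\mathrm U_P$ and $\mathrm W_P$ are the operators of Atkin and Lehner.

\begin{lemma}\label{la:sturm}
Let $P\equiv1\pmod\ell$ be a prime not dividing $M$, and put $C=[\SL_2(\ZZ):\Gamma_0(M)]$. Let
$g=\sum b(m)q^m\in S_2(\Gamma_0(MP),\ZZ_\ell)$ satisfy $g|\mathrm W_P=-g|\mathrm U_P$. If
$\ell\mid b(m)$ for all $m\le CP$ with $P\nmid m$, then $\ell\mid b(m)$ for all $m$ with $P\nmid m$.
\end{lemma}

\begin{proof}
Put $g_1=g|\mathrm U_P$. The trace of $g^2|\mathrm W_P=g_1^2$ to level $M$ is
\[
  g_2=g_1^2+P^{-1}(g^2)|\mathrm U_P\in S_4(\Gamma_0(M),\ZZ_\ell).
\]
By assumption $g\equiv g_1(q^P)$ modulo $(\ell,q^{CP+1})$. Hence $g_2\equiv2g_1^2$ modulo
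$(\ell,q^{C+1})$. The form $2g^2-g_2(q^P)$ has weight $4$ and level $MP$, and it vanishes modulo
$(\ell,q^{CP+1})$. Since $C(P+1)/3\le CP$, it vanishes modulo $\ell$.

Thus the reduction $\bar g$ satisfies $\bar g(\zeta q)^2=\bar g(q)^2$ for a primitive $P$-th root of
unity $\zeta\in\overline\FF_\ell$. As $P$ is odd, this forces $\bar g(\zeta q)=\bar g(q)$.
\end{proof}

\begin{corollary}\label{cor:sturm}
Let $P\equiv1\pmod\ell$ be a prime not dividing $M_1$. Let $\Pi$ be a set of newforms of weight $2$
and trivial character whose levels divide $M_1P$ and are divisible by $P$. Let
$\TT\subset\widetilde\TT$ be the $\ZZ_\ell$-algebras spanned by the vectors
$T_m=(a_m(\pi))_{\pi\in\Pi}$ with $m$ prime to $M_1P$ and to $M_1$, respectively. Then every element
of $\TT$ is congruent modulo $\ell\widetilde\TT$ to an integral combination of the $T_m$ with $m$
prime to $M_1P$ and $m\le CP$. Here $C$ depends only on $M_1$.
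\end{corollary}

\begin{proof}
Lift a linear form on $\widetilde\TT/\ell\widetilde\TT$ to $\mu\colon\widetilde\TT\to\ZZ_\ell$. The
series $g=\sum_{\gcd(m,M_1)=1}\mu(T_m)q^m$ is a linear combination of forms $g'(q^d)$, where
$d\mid M_1^2$ and $g'$ is conjugate to a member of $\Pi$. So $g$ has level $M_1^3P$ and satisfies
$g|\mathrm W_P=-g|\mathrm U_P$. By Lemma~\ref{la:sturm}, if the linear form kills the listed $T_m$,
then it kills the image of $\TT$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

Throughout this section $n=\ell^k$. We begin with the computation that detects the exact power of
$\ell$. Let $\varphi(j)\in\{0,\dots,\ell-1\}$ be the residue of $j^2$ modulo $\ell$. For
$F\in\ZZ_\ell[s]$, write $F(\delta+\delta^{-1})=\sum_{j\in\ZZ}F_j\delta^j$ as a Laurent polynomial,
and put $\langle\varphi,F\rangle=\sum_j\varphi(j)F_j$.

\begin{lemma}\label{la:derivative}
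If $F'\in n\ZZ_\ell[s]$, then $\langle\varphi,F\rangle\equiv2F'(2)\pmod{\ell n}$.
\end{lemma}

\begin{proof}
Applying $\delta\frac{d}{d\delta}$ once shows that $jF_j\in n\ZZ_\ell$. Applying it twice and setting
$\delta=1$ gives $\sum j^2F_j=2F'(2)$. If $\ell\nmid j$, then $n\mid F_j$ and
$\ell\mid\varphi(j)-j^2$. If $\ell\mid j$, then $\varphi(j)=0$ and $\ell n\mid j^2F_j$.
\end{proof}

We will also use the following facts, in which $a=x+y$ and $d=xy$:
\begin{equation}\label{eq:dickson}
  C_n(a,d)\equiv a^n\pmod\ell,\qquad
  \frac1n\frac{\partial C_n}{\partial a}=\frac{x^n-y^n}{x-y}\equiv(a^2-4d)^{(n-1)/2}\pmod\ell.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{Step 1: Choices.}
We may enlarge $S$. Arrange that $S_+$ contains a prime $\equiv-1\pmod{12}$. If $\ell=3$ and
$2\in S_-$, put $w=2$. Otherwise add to $S_-$ a new prime $w$ with $\ell\,\|\,w+1$. Pick one more
prime $v_0\notin S$ and apply Section~\ref{sec:rigid} with $\Sigma_0=S\cup\{\ell,v_0\}$. We obtain
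$\rb$, $\Sigma$, $Q$, $\cP$, and $\rho_\epsilon$. Adding $v_0$ to $S_+$ if necessary, we may assume
that $(\Sigma\cup Q)\setminus S_+$ has even cardinality.

Since $\rho_\epsilon$ is nontrivial, the proof of Lemma~\ref{la:step} shows that its image contains
$1+\epsilon\,\ad$. So we can fix primes $p_1,p_2\notin\Sigma\cup Q$ such that $\rb(\Frob_{p_1})$ and
$\rb(\Frob_{p_2})$ have the same irreducible characteristic polynomial, while
\begin{equation}\label{eq:p1p2}
  \tr\rho_\epsilon(\Frob_{p_1})\ne\tr\rho_\epsilon(\Frob_{p_2}).
\end{equation}

Now let $P\in\cP$. All implied constants below are independent of $P$. Put
$N=\Sigma\cup Q\cup\{P\}$, and let $B$ be the definite quaternion algebra whose finite ramified primes
are those of $N\setminus S_+$. Identify the quotient of order $\ell$ of
$\FF_{w^2}^\times/\FF_w^\times$ with $\Delta$, so that $\tau$ corresponds to $\delta$. Define $f_v$ as
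follows.
\begin{itemize}[nosep]
\item For $v\in S_+$, it is $\vol(J)^{-1}\mathbf1_{J\diag(v^n,1)J}$, with $J$ the Iwahori subgroup.
\item For $v\in S_-\setminus\{w\}$, it is the indicator function of the $\gamma\in U_v$ such that
$\red\gamma$ lies outside the subgroup of index $2$ (of index $3$, if $v=2$).
\item For $v=w$, it is supported on $U_w$, and $f_w(\gamma)=\varphi(j)$ if $\red\gamma$ maps to
$\delta^j$.
\item For $v\in S_0\cup\{P\}$, it is the indicator function of $G_v\setminus U_v$.
\item For the remaining $v\in N$, it is $\mathbf1_{U_v}$.
\end{itemize}

\medskip\noindent
\emph{Step 2: The geometric side.}
For $v\in S_+$, the support of $f_v$ is represented by integral matrices with unit trace and
determinant of valuation $n$. For $v\in S_-$, it consists of units whose residue is not in $\FF_v$.
For $v\in S_0\cup\{P\}$, it consists of elements whose norm has odd valuation. So every relevant
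$\gamma$ has infinite order, and $L=L_\gamma$ has type $S$ and is ramified at $P$. The split prime
$\equiv-1\pmod{12}$ excludes $\QQ(\sqrt{-1})$ and $\QQ(\sqrt{-3})$. Hence
Proposition~\ref{prop:trace} applies, and all orbital integrals are integers.

Suppose that $\gamma$ contributes to $\lambda_f(t_{m^n})$. By Proposition~\ref{prop:trace}(2), it has
an integral representative of norm $\ll Pm^n$, so $D_L\ll Pm^n$. By
Proposition~\ref{prop:trace}(3), we have $(\gamma/\bar\gamma)=\mathfrak b^n$ for a fractional ideal
$\mathfrak b$. If the class of $\mathfrak b$ had order less than $n$, then $\gamma/\bar\gamma$ would
be an $\ell$-th power in $L$. Since $\gamma/\bar\gamma\equiv\gamma^{1-w}\pmod w$ and
$\ell\nmid w-1$, this would give $f_w(\gamma)=\varphi(0)=0$. So $\Cl_L$ has an element of order $n$.

Consequently, it suffices to find $m$ prime to $N$ with
\begin{equation}\label{eq:goal}
  m\ll P^{k+1}\qquad\text{and}\qquad\lambda_f(t_{m^n})\not\equiv0\pmod{\ell n}.
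\end{equation}
Indeed, some contributing $L$ then has $\ell n\nmid h_L$. This field satisfies (i) and (ii), is
ramified at $P$, and has $D_L\ll P^{1/\kappa}$. Let $P$ run through $\cP\cap[Y,2Y]$, where $Y$ is a
small constant times $X^\kappa$. There are $\gg X^\kappa/\log X$ such primes, and a field with
$D_L\le X$ is ramified at boundedly many of them.

\medskip\noindent
\emph{Step 3: The newforms that lift $\rb$.}
Let $\Pi$ be the set of infinite-dimensional $\pi$ with $\tr\pi(f)\ne0$. Let $\pi\in\Pi$ satisfy
$\rb_\pi\cong\rb$, and let $v\in N\setminus\{w\}$. We claim that $\pi_v$ corresponds to
$\mathrm{St}\otimes\eta$ for some $\eta$ with $\eta^2=1$.

If $v\in S_+$, then $\pi_v$ has an Iwahori-fixed vector, and it is ramified by
Lemma~\ref{la:rhobar} and Theorem~\ref{thm:lg}(1). This gives the claim. If $v\notin S_+$, then $f_v$
factors through an abelian quotient of $G_v$, so $\pi_v$ is a character. The one exception is
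$v=2\in S_-$, where $\pi_v$ might contain a character of $U_v$ of order $3$. But then $\ell\ne3$, and
Theorem~\ref{thm:lg}(3) contradicts \eqref{eq:shape}.

The stable line in \eqref{eq:shape} is unique, so $\eta=\eta_v$ by Theorem~\ref{thm:lg}(2). Hence
$\rho_\pi$ is a point of $R_{Q\cup\{P\}}=\Lambda$. By \eqref{eq:Lambda}, these points correspond to
the characters $\theta$ of $\Delta$ up to inversion.

Conversely, each of these points comes from a newform $\pi_\theta$. This follows from the modularity
lifting theorem \cite{Wi95,TW,Di}: if $\ell$ is odd and $\rb$ is modular and absolutely irreducible
over $\QQ(\mu_\ell)$, then every finitely ramified lift with determinant $\chi$ that is ordinary at
$\ell$ is modular of weight $2$. The newform $\pi_\theta$ is $\mathrm{St}\otimes\eta_v$ at
$v\in N\setminus\{w\}$, and also at $w$ if $\theta=1$. If $\theta\ne1$, its Galois representation is
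irreducible on $\Gamma_w$. So $\pi_\theta$ occurs on $G$, and Theorem~\ref{thm:lg} determines its
local traces.

At $v\ne w$ the trace of $f_v$ is $\pm1$ or $\frac12$, or it is $\frac23$ and $\ell\ne3$. The product
of these traces is a unit $c_0\in\ZZ_\ell^\times$ independent of $\theta$. Put
$\hat\varphi(\theta)=\ell^{-1}\sum_{j\bmod\ell}\varphi(j)\theta(\delta^j)$. The trace of $f_w$ is
$\hat\varphi(1)>0$ for $\theta=1$, and $\hat\varphi(\theta)+\hat\varphi(\theta^{-1})$ otherwise.

For $p\notin N$, choose $A_p\in\ZZ_\ell[s]$ representing the trace of $\Frob_p$ in the universal
deformation. Let $t\mapsto F_t$ be the homomorphism $\cH\to\ZZ_\ell[s]$ with $T_p\mapsto A_p$. By
orthogonality of characters, the contribution of the $\pi_\theta$ to \eqref{eq:lambda} is
\begin{equation}\label{eq:component}
  c_0\sum_{\theta\in\hat\Delta}\hat\varphi(\theta)\,F_t\big(\theta(\delta)+\theta(\delta)^{-1}\big)
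  =c_0\langle\varphi,F_t\rangle.
\end{equation}

\medskip\noindent
\emph{Step 4: Removing the other representations.}
The element $z=t_{p_1^n}^2-(1+p_1^n)^2$ vanishes on all one-dimensional $\pi$. The levels of the
members of $\Pi$ are divisible by $P$ and divide $M_1P$, where $M_1=\prod_{v\in\Sigma\cup Q}v^2$. Let
$\TT$ and $\widetilde\TT=\TT+T_P\TT$ be as in Corollary~\ref{cor:sturm}. The form
$t\mapsto\lambda_f(zt)$ factors through $\TT$, and \eqref{eq:lambda} extends it to $\widetilde\TT$.
This extension has values in $\ZZ_\ell$. Indeed, multiplication by $T_P$ amounts, up to sign, to
replacing $f_P$ by $\mathbf1_{U_P}$, and Proposition~\ref{prop:trace} applies to that test function
as well.

The eigenvalues of $\rb$ define a maximal ideal of $\TT$ with residue field $\FF_\ell$. Its
idempotent $e\in\TT$ equals $1$ at the $\pi_\theta$ in $\Pi$ and $0$ at the other members of $\Pi$. By
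Corollary~\ref{cor:sturm}, there are integers $b_m$ with
$e\equiv\sum_{m\le CP}b_mt_m\pmod{\ell\widetilde\TT}$, where $m$ is prime to $N$. We raise this to
the $n$-th power and use \eqref{eq:dickson}. The result is
\[
  e\equiv e_0\pmod{\ell\widetilde\TT},\qquad\text{where}\quad
  e_0=\sum_{m\le CP}b_m\,t_{m^n}\in\cH.
\]
In particular $(1-e)e_0^{k+1}\in\ell n\widetilde\TT$. Put
\[
  u=z\,e_0^{k+1},\qquad y=t_{p_1^n}-t_{p_2^n}.
\]
The integrality just proved and \eqref{eq:component} give
\begin{equation}\label{eq:isolated}
  \lambda_f(uy)\equiv c_0\langle\varphi,F_uF_y\rangle\pmod{\ell n}.
\end{equation}

\medskip\noindent
\emph{Step 5: Non-vanishing.}
We have $t_{p^{nj}}=C_n(t_{p^j},p^j)$ for $j\ge1$. So by \eqref{eq:dickson} the derivatives of $F_u$
and $F_y$ are divisible by $n$. Let $a\in\FF_\ell$ be the common trace of $\rb(\Frob_{p_1})$ and
$\rb(\Frob_{p_2})$. Their characteristic polynomial is irreducible, so $a^2\ne(1+p_1)^2$ and
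$a^2\ne4p_1$ in $\FF_\ell$. Since also $F_{e_0}(2)\equiv1\pmod\ell$, the value $F_u(2)$ is a unit. On
the other hand $\ell\mid F_y(2)$. Lemma~\ref{la:derivative} and \eqref{eq:dickson} therefore give
\[
  \langle\varphi,F_uF_y\rangle
  \equiv2n\,F_u(2)\,(a^2-4p_1)^{(n-1)/2}\,\big(A_{p_1}'(2)-A_{p_2}'(2)\big)\pmod{\ell n}.
\]
By Proposition~\ref{prop:rigid}, we have
$\tr\rho_\epsilon(\Frob_{p_i})=a+A_{p_i}'(2)\epsilon$. So the last factor is a unit by
\eqref{eq:p1p2}, and \eqref{eq:isolated} shows that $\lambda_f(uy)\not\equiv0\pmod{\ell n}$.

By \eqref{eq:mult}, the element $uy$ is an integral combination of the $t_{m^n}$ with
$m\ll P^{k+1}$. One of them satisfies \eqref{eq:goal}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}\label{sec:BC}

In this section $\ell$ is any prime and $n$ is any positive integer. We first compare traces of
$n$-th powers with traces of squares. Let $E/\QQ_\ell$ be a finite extension with ring of integers
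$\mathcal O$ and maximal ideal $\fl$. Let $\zeta\in\mathcal O$ have odd prime order $r>2n$, with
$r\ne\ell$. Let $A$ be a finite product of copies of $\mathcal O$.

\begin{lemma}\label{la:powers}
Let $H\subset\SL_2(A)$ be a subgroup containing $\iota=\diag(\zeta,\zeta^{-1})$. Assume that for each
factor of $A$, some element of $H$ has four unit entries in that factor. Let $\lambda\colon A\to E$
be $\mathcal O$-linear, and suppose that
\[
  \lambda\big(\tr\big((\iota^ig\iota^jg^{-1})^n\big)\big)\in n\fl
  \qquad\text{for all }g\in H\text{ and }i,j\in\ZZ.
\]
Then $\lambda(\tr(g^2))\in\fl$ for all $g\in H$.
\end{lemma}

\begin{proof}
Let $g=\mat abcd$ and $g'=\mat{a'}{b'}{c'}{d'}$ run through $H$. We have
\[
  \tr(\iota^ig\iota^jg^{-1})=y+ad\,(x-y),\qquad
  x=\zeta^{i+j}+\zeta^{-i-j},\quad y=\zeta^{i-j}+\zeta^{j-i}.
\]
Here $x$ and $y$ independently take $(r+1)/2>n$ values that are distinct modulo $\fl$. By
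interpolation, the polynomial $\lambda(C_n(y+ad\,(x-y),1))$ in $x$ and $y$ has coefficients in $n\fl$.
In the variables $y$ and $x-y$, its coefficient of $y^{n-1}(x-y)$ is $n\lambda(ad)$. Hence
$\lambda(V)\subset\fl$, where $V$ is the $\mathcal O$-span of all products $ad$. Note that $1\in V$
and $\tr(g^2)=a^2+d^2+2ad-2$.

Let $R$ be the $\mathcal O$-algebra generated by all $a^2$. It contains $d^2$, as we see from
$g^{-1}$. It thus suffices to show that $R\subset V$. Let $W$ be the $\mathcal O$-span of all products
$ac\cdot a'b'$. Consider
\[
  g\iota^ig'=
  \begin{pmatrix}aa'\zeta^i+bc'\zeta^{-i}&ab'\zeta^i+bd'\zeta^{-i}\\
  ca'\zeta^i+dc'\zeta^{-i}&cb'\zeta^i+dd'\zeta^{-i}\end{pmatrix}.
\]
In a product of two entries, we can isolate the coefficient of $\zeta^{\pm2i}$ by averaging over $i$.
The product of the diagonal entries gives $W\subset V$. The product of the top entries shows that
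$a^2\cdot a'b'$ lies in the span of all products $ab$, so $W$ is an $R$-module.

Now take $g'=g^{-1}$. By definition $u=abcd$ lies in $W$. The square of the top left entry gives
$b^2c^2\in R$, so $u^2\in R$. The product of the four entries of $g\iota g^{-1}$ also lies in $W$. It
equals $\nu^2u^2-\nu u$ with the unit $\nu=(\zeta-\zeta^{-1})^2$, so $u^2\in W$.

Thus the ideal $W\cap R$ of $R$ contains every $(abcd)^2$. By assumption it lies in no maximal ideal
of $A$. Since $A$ is finite over $R$, it equals $R$. Hence $R\subset W\subset V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
\emph{Step 1: Choices.}
Let $p_0\notin S\cup\{2,3,\ell\}$ ramify in $L_0$. Choose a prime $w\equiv1\pmod{2n}$ that splits in
$L_0$, and a primitive root $u$ modulo $w$. There are infinitely many integers $\alpha$ of $L_0$ of
prime norm $m$ such that $\alpha$ is congruent to $u$ and to $1$ modulo the two primes above $w$,
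and $\alpha\equiv1+\sqrt{-D_{L_0}}\pmod{p_0}$. Fix one with $m$ large, and put $\gamma_0=\alpha^2$.

Let $\Sigma$ consist of $S$, the primes $2,3,\ell,w$, and the primes dividing the conductor of
$\ZZ[\gamma_0]$. Then $p_0,m\notin\Sigma$, because $\gamma_0$ is not congruent to a rational integer
modulo either of them. Let $r>2n$ be a large prime.

We claim that there is a large prime $q$ such that
\begin{equation}\label{eq:q}
  q\equiv1\ \Big(\mathrm{mod}\ 8\prod_{v\in\Sigma}v\Big),\qquad q\equiv-1\pmod r,
\end{equation}
$q$ is inert in $L_0$, and $\alpha$ is not an $r$-th power modulo $q$. It will serve as a good
dihedral prime in the sense of Khare and Wintenberger \cite{KW}. The field
$K=L_0(\mu_r,(\alpha/\bar\alpha)^{1/r})$ is Galois over $\QQ$. Its Galois group is generated by the
inertia groups above $m$, $r$, and $p_0$. So $K$ is linearly disjoint from every cyclotomic field
unramified outside $\Sigma$. Let $\sigma$ generate $\mathrm{Gal}(K/L_0(\mu_r))$. Complex conjugation
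$c$ inverts all $r$-th roots of $1$ and of $\alpha/\bar\alpha$, so it commutes with $\sigma$, and
$(c\sigma)^2=\sigma^2\ne1$. Any large $q$ with Frobenius $c\sigma$ that satisfies the first congruence
in \eqref{eq:q} has the required properties.

Let $B$ be ramified exactly at $q$ and $\infty$, embed $L_0$ in $B$, and put $N=\Sigma\cup\{q\}$. Let
$\theta$ be a character of $\FF_{q^2}^\times/\FF_q^\times$ of order $r$. Let $f_q$ equal
$\theta\circ\red$ on $U_q$ and vanish elsewhere. Its orbital integrals are algebraic integers. Since
$\theta(\gamma_0)\ne1$, the integral $O_q(\gamma_0,f_q)=\theta(\gamma_0)+\theta(\gamma_0)^{-1}$ is a
unit.

Let $v\in\Sigma$. The conjugacy classes near $\gamma_0$ are parametrized by
$\beta(\gamma)=\tr(\gamma)^2/\Nrd(\gamma)$, and orbital integrals are locally constant on them. Take
a function with orbital integral $1$ at $\gamma_0$. Restrict it to $\beta^{-1}(\Omega_v)$, where
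$\Omega_v\subset\QQ_v$ is a small compact open neighborhood of $\beta(\gamma_0)$, and call the result
$f_v$. For small enough $\Omega_v$, every relevant $\gamma$ has these properties:
\begin{itemize}[nosep]
\item it has infinite order, and $O_v(\gamma,f_v)=1$ for $v\in\Sigma$;
\item for $v\in\Sigma$, we have $L_\gamma\otimes\QQ_v\cong L_0\otimes\QQ_v$, and $\gamma$ is represented
by a unit at $v$;
\item $\gamma/\bar\gamma\equiv u^{\pm2}$ modulo the primes above $w$;
\item if $\beta(\gamma)=x^2/m^2$ for an integer $|x|\le2m$, then $\beta(\gamma)=\beta(\gamma_0)$.
\end{itemize}
As $q\equiv1\pmod{12}$, neither $\QQ(\sqrt{-1})$ nor $\QQ(\sqrt{-3})$ embeds in $B$. So
Proposition~\ref{prop:trace} applies. By the last property, only the class of $\gamma_0$ contributes
to $\lambda_f(t_{m^2})$. Therefore
\begin{equation}\label{eq:seed}
  \lambda_f(t_{m^2})=h_{L_0}\big(\theta(\gamma_0)+\theta(\gamma_0)^{-1}\big)
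  \quad\text{is an $\ell$-adic unit.}
\end{equation}

\medskip\noindent
\emph{Step 2: The spectral side.}
Let $\Pi$ be the set of $\pi$ with $\tr\pi(f)\ne0$. All its members are infinite-dimensional, and
$\rho_\pi|_{I_q}\cong\theta\oplus\theta^{-1}$ by Theorem~\ref{thm:lg}(3). Take $E$ large enough to
contain all coefficients and the square roots of all elements of $\ZZ_\ell^\times$. Put
$A=\mathcal O^\Pi$ and $\rho=(\rho_\pi)_\pi\colon\Gamma\to\GL_2(A)$. Choose bases in which a fixed
element of $I_q$ acts as $\iota=\diag(\zeta,\zeta^{-1})$. Let $H\subset\SL_2(A)$ be the group of all
$\pm\rho(\sigma)/\sqrt{\chi(\sigma)}$, and define $\lambda((x_\pi)_\pi)=\sum_\pi\tr\pi(f)\,x_\pi$.

We check the assumption on $H$ in Lemma~\ref{la:powers}. Fix $\pi$. Since $q\equiv-1\pmod r$, a
Frobenius element at $q$ has antidiagonal image $\phi$ under $\rb_\pi$. Suppose that the image of
$\rb_\pi$ consisted of diagonal and antidiagonal matrices. Then the diagonal ones would cut out a
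quadratic field, unramified at all primes outside $\Sigma$, in which $q$ is inert. This contradicts
\eqref{eq:q}.

So some element of the image has at most one zero entry. If it has one, multiply it by $\phi$ on
either side as needed to make it upper triangular. Its commutator with $\iota$ is $\mat1b01$ with
$b\ne0$. Conjugation by $\iota$ and by $\phi$ gives $\mat1{\zeta^2b}01$ and $\mat10c1$ with $c\ne0$.
One of $\mat1b01\mat10c1$ and $\mat1{\zeta^2b}01\mat10c1$ has no zero entry, as required.

By \eqref{eq:seed}, the conclusion of Lemma~\ref{la:powers} fails for $g=\rho(\Frob_m)/\sqrt m$. Hence
$\lambda(\tr\rho(\sigma^n))\notin n\fl$ for some $\sigma$ in the normal subgroup generated by $I_q$.
This $\sigma$ acts trivially on $\QQ(\mu_w)$. By continuity and Chebotarev's theorem, there is a prime
$p\notin N$ with
\[
  p\equiv1\pmod w\qquad\text{and}\qquad\lambda_f(t_{p^n})\notin n\fl.
\]

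\medskip\noindent
\emph{Step 3: The geometric side.}
By \eqref{eq:trace}, some $\gamma$ contributing to $\lambda_f(t_{p^n})$ has
$\ord_\ell(h_L)\le\ord_\ell(n)$, where $L=L_\gamma$. This field has the required completions at $S$.
The element $\gamma$ is represented by a unit at every prime other than $p$, and $\gamma/\bar\gamma$
is not a root of unity. By Proposition~\ref{prop:trace}(3), the prime $p$ splits in $L$, and we can
scale $\gamma$ so that $(\gamma)=\mathfrak p^n$ with $\mathfrak p\mid p$.

Suppose that $\mathfrak p^{n/d}=(\gamma_1)$ for a prime $d\mid n$. Then $\gamma=\pm\gamma_1^d$, and so
$\gamma/\bar\gamma=\gamma_1^{2d}/p^n$ is a $2d$-th power modulo each prime above $w$. But
$u^{\pm2}$ is not a $2d$-th power modulo $w$, because $2d\mid w-1$. Hence the class of $\mathfrak p$
has order exactly $n$. The index of the subgroup that it generates is prime to $\ell$, since
$\ord_\ell(h_L)\le\ord_\ell(n)$.
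\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Any finite set of fields can be excluded by enlarging $S_+$, so it suffices to find one field. By
Theorem~\ref{thm:C}, we only need a field $L_0$ of type $S$ with $\ell\nmid h_{L_0}$ that is ramified
at a large prime $p_0$. For odd $\ell$, add $p_0$ to $S_0$ and apply Theorem~\ref{thm:A} with $k=0$.
For $\ell=2$, Dirichlet's theorem gives a large prime $p_0\equiv3\pmod4$ such that
$\QQ(\sqrt{-p_0})$ has type $S$. Its class number is odd by genus theory.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Be} O.~Beckwith, Indivisibility of class numbers of imaginary quadratic fields,
\emph{Res. Math. Sci.} 4 (2017).
\bibitem{BRR} O.~Beckwith, M.~Raum, and O.~K.~Richter, Imaginary quadratic fields with
$\ell$-torsion-free class groups and specified split primes, arXiv preprint (2023).
\bibitem{BV} M.~Bhargava and I.~Varma, The mean number of $3$-torsion elements in the class groups
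and ideal groups of quadratic orders, \emph{Proc. Lond. Math. Soc.} 112 (2016).
\bibitem{Br} J.~H.~Bruinier, Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral
weight modular forms, \emph{Duke Math. J.} 98 (1999).
\bibitem{Ca} H.~Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires
de Hilbert, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 19 (1986).
\bibitem{CL} H.~Cohen and H.~W.~Lenstra, Jr., Heuristics on class groups of number fields,
Lecture Notes in Math. 1068 (1984).
\bibitem{DDT} H.~Darmon, F.~Diamond, and R.~Taylor, Fermat's last theorem,
\emph{Current Developments in Mathematics} (1995).
\bibitem{Di} F.~Diamond, On deformation rings and Hecke rings, \emph{Ann. of Math.} 144 (1996).
\bibitem{DMW} C.~Dominguez, S.~J.~Miller, and S.~Wong, Quadratic fields with cyclic $2$-class
groups, \emph{J. Number Theory} 133 (2013).
\bibitem{Ha} P.~Hartung, Proof of the existence of infinitely many imaginary quadratic fields whose
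class number is not divisible by $3$, \emph{J. Number Theory} 6 (1974).
\bibitem{Ho} T.~Ho\`ang, Relative class numbers of CM extensions: valuation bounds and
indivisibility, arXiv:2611.36495 (2026).
\bibitem{Hor} K.~Horie, Trace formulae and imaginary quadratic fields, \emph{Math. Ann.} 288 (1990).
\bibitem{JL} H.~Jacquet and R.~P.~Langlands, \emph{Automorphic forms on $\GL(2)$},
Lecture Notes in Math. 114 (1970).
\bibitem{KR} C.~Khare and R.~Ramakrishna, Finiteness of Selmer groups and deformation rings,
\emph{Invent. Math.} 154 (2003).
\bibitem{KW} C.~Khare and J.-P.~Wintenberger, Serre's modularity conjecture (I),
\emph{Invent. Math.} 178 (2009).
\bibitem{KO} W.~Kohnen and K.~Ono, Indivisibility of class numbers of imaginary quadratic fields and
orders of Tate--Shafarevich groups of elliptic curves with complex multiplication,
\emph{Invent. Math.} 135 (1999).
\bibitem{Na} T.~Nagell, \"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper,
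\emph{Abh. Math. Sem. Univ. Hamburg} 1 (1922).
\bibitem{Ra} R.~Ramakrishna, Deforming Galois representations and the conjectures of Serre and
Fontaine--Mazur, \emph{Ann. of Math.} 156 (2002).
\bibitem{Sa} T.~Saito, Modular forms and $p$-adic Hodge theory, \emph{Invent. Math.} 129 (1997).
\bibitem{Sm} A.~Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture,
arXiv:1702.02325 (2017).
\bibitem{So} K.~Soundararajan, Divisibility of class numbers of imaginary quadratic fields,
\emph{J. Lond. Math. Soc.} 61 (2000).
\bibitem{St} J.~Sturm, On the congruence of modular forms, Lecture Notes in Math. 1240 (1987).
\bibitem{Ta} R.~Taylor, On icosahedral Artin representations II, \emph{Amer. J. Math.} 125 (2003).
\bibitem{TW} R.~Taylor and A.~Wiles, Ring-theoretic properties of certain Hecke algebras,
\emph{Ann. of Math.} 141 (1995).
\bibitem{Wi95} A.~Wiles, Modular elliptic curves and Fermat's last theorem,
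\emph{Ann. of Math.} 141 (1995).
\bibitem{Wi15} A.~Wiles, On class groups of imaginary quadratic fields,
\emph{J. Lond. Math. Soc.} 92 (2015).
\bibitem{Ya} Y.~Yamamoto, On unramified Galois extensions of quadratic number fields,
\emph{Osaka J. Math.} 7 (1970).
\end{thebibliography}

\end{document}
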